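\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{question}[thmi]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lox}{Lox}
\DeclareMathOperator{\BIG}{Big}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\Dom}{\mathfrak S}
\newcommand{\PP}{\mathfrak P}
\newcommand{\WW}{\mathfrak W}
\newcommand{\dist}{\mathsf d}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[A uniform Tits alternative for HHG]{A uniform Tits alternative for hierarchically hyperbolic groups}
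\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Durham, Hagen and Sisto proved a Tits alternative, an omnibus subgroup theorem and a rank-rigidity theorem for hierarchically hyperbolic groups. We strengthen all three to statements about words of controlled length. For every hierarchically hyperbolic group there is an integer $N$ such that any finite subset either generates a virtually abelian group or yields two words of length at most $N$ that freely generate a free group. No hypothesis on torsion, colourability or acylindricity is needed. This answers questions of Abbott--Ng--Spriano and Wan--Yang. The short free subgroup can be taken to have large rank, which determines exactly the subgroups with uniform product set growth. Irreducible axial and rank-one elements can also be found uniformly quickly. The corresponding uniform omnibus theorem is false in general, and we prove a sharp substitute.
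\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Hierarchically hyperbolic spaces (HHS) and groups (HHG) were introduced by Behrstock, Hagen and Sisto \cite{BHS17,BHS19}. Examples of HHGs include hyperbolic groups, mapping class groups, and groups acting geometrically on CAT(0) cube complexes with factor systems. In \cite{DHS17}, Durham, Hagen and Sisto constructed a boundary for these spaces and used it to detect irreducible axial elements. From this they derived a Tits alternative, an omnibus subgroup theorem and a rank-rigidity theorem; see also \cite{DHS20,PS}. Each of these results says that certain elements exist, with no control on their length as words in a given generating set. Our aim is to supply that control, for all finitely generated subgroups of all HHGs.

Throughout, $T$ denotes a finite symmetric subset of a group that contains the identity, and $H=\langle T\rangle$. Thus $T^n$ is the ball of radius $n$ in $H$.

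\subsection*{Short free subgroups}
A \emph{free basis} is a set that freely generates a free group. The \emph{FC-centre} of $H$ is the subgroup of elements with finite conjugacy class. We call $A\le H$ \emph{virtually central} if it has a finitely generated abelian subgroup of finite index whose centralizer has finite index in $H$. An action on a metric space is \emph{uniformly proper} if, for each $s$, the number of elements moving a point at most $s$ is bounded independently of the point. The action of an HHG on itself has this property.

\begin{thmi}[Uniform Tits alternative]\label{thm:tits}
Let $G$ be an HHG or, more generally, a group acting uniformly properly by automorphisms on an HHS. There exists $N$ such that, for every $T\subseteq G$, either $H$ is virtually abelian or all of the following hold.
\begin{enumerate}
\item $T^N$ contains a free basis of cardinality $2$.
\item There is a virtually central subgroup $A\le H$ such that $T^N$ contains a free basis whose cardinality is the number of left cosets of $A$ that meet $T$.
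\item If $H$ has finite FC-centre, then $T^N$ contains a free basis of cardinality $|T|$.
\end{enumerate}
\end{thmi}

\begin{cori}[Growth]\label{cor:growth}
Let $G$ and $N$ be as in Theorem~\ref{thm:tits}, and let $T\subseteq G$.
\begin{enumerate}
\item If $H$ is not virtually abelian, then $|T^{Nn}|\ge2^n$ for all $n$.
\item If $H$ is infinite with finite FC-centre, then $|T^n|\ge|T|^{n/2N}$ for all $n$. If $H$ has infinite FC-centre, then there is no $\beta>0$ such that $|T_1^n|\ge|T_1|^{\beta n}$ for all $n$ and all finite symmetric generating sets $T_1\ni1$ of $H$.
\item If $|T^3|\le K|T|$, then $T$ is covered by at most $K^N$ left cosets of a virtually abelian subgroup.
\end{enumerate}
\end{cori}

Results of this kind go back to Koubi \cite{Koubi} for hyperbolic groups and to Mangahas \cite{Man10} for subgroups of mapping class groups. Product set growth was proved for hyperbolic groups by Delzant--Steenbock \cite{DS} and for mapping class groups by Kerr \cite{Kerr}.

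For HHGs, the closest earlier results are the following. Abbott, Ng and Spriano \cite{ANS} proved that a virtually torsion-free HHG has uniform exponential growth unless it is quasi-isometric to a product with $\Z$, and found short free subgroups under further hypotheses. They asked whether every HHG is virtually abelian or of uniform exponential growth. Wan and Yang \cite{WY} used proper actions on products of hyperbolic spaces to treat subgroups under a colourability hypothesis, and obtained product set growth when the actions on the factors are weakly acylindrical. Their Question~1.3 asks about the non-colourable case. Corollary~\ref{cor:growth}(1) answers both questions. Acylindrical hyperbolicity alone does not imply uniform exponential growth \cite{SS}.

\subsection*{The omnibus subgroup theorem}
For an automorphism $g$ of an HHS, let $\Lox(g)$ be the set of domains $U$ such that some power of $g$ fixes $U$ and is loxodromic on $\C U$. In an HHG this is the set $\BIG(g)$ of domains on which $\langle g\rangle$ is unbounded \cite[Theorem~3.1]{DHS20}. We call $g\in H$ an \emph{omnibus element} if, for all $h\in H$, each member of $\Lox(h)$ is nested in a member of $\Lox(g)$. As in \cite{DHS17}, $\mathfrak A(H)$ is the set of maximal domains to which $H$ has unbounded projection.

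Theorem~9.20 of \cite{DHS17} produces omnibus elements in countable, hierarchically acylindrical groups of automorphisms of proper HHS. Petyt and Spriano \cite{PS} relaxed the acylindricity hypothesis for subgroups of HHGs. Uniformly short omnibus elements were found by Mangahas \cite{Man13} for subgroups of mapping class groups, and by Zalloum \cite{Zal} for generating sets of virtually special groups.

In general, the relevant quantity is the rate $\ell_U(T)$ at which $T^n$ spreads out in $\C U$; see Definition~\ref{defn:rate}. Let $\lambda(T)\in(0,1]$ be the minimum of $1$ and the positive rates of domains with finite $H$--orbit.

\begin{thmi}[Quantitative omnibus theorem]\label{thm:omnibus}
Let $(\X,\Dom)$ be an HHS.
\begin{enumerate}
\item Every group $H$ acting on $(\X,\Dom)$ by automorphisms contains an omnibus element $g$. If $H$ is a finitely generated subgroup of an HHG, then $\BIG(g)=\mathfrak A(H)$.
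\item There exists $N=N(\X,\Dom)$ such that, for every $T$, the set $T^{\lceil N/\lambda(T)\rceil}$ contains an omnibus element $g$ with translation length at least $1$ on each member of $\Lox(g)$. If $\lambda(T)<1$, then no such element has word length less than $1/\lambda(T)$.
\item If $\X$ is a CAT(0) cube complex with a factor system, and $T$ ranges over sets of cubical automorphisms preserving that system, then $\lambda(T)$ is bounded away from $0$.
\item There are an HHG structure on $F_2\times\Z$ and subsets $T_n$ such that $T_n^n$ contains no omnibus element of $\langle T_n\rangle$.
\end{enumerate}
\end{thmi}

\subsection*{Irreducible axials and rank-rigidity}
Let $S$ be the maximal domain. In our notation, $g$ is \emph{irreducible axial} if $S\in\Lox(g)$. It is \emph{rank-one} if there exists $U\in\Lox(g)$ such that $\C V$ is bounded for all $V\perp U$.

\begin{thmi}[Uniform rank-rigidity]\label{thm:rank}
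Let $G$ be as in Theorem~\ref{thm:tits}. There exists $N$ such that the following hold whenever $T\subseteq G$ generates an infinite group $H$.
\begin{enumerate}
\item Either $T^N$ contains an irreducible axial element, or a subgroup of $H$ of index at most $N$ fixes a domain other than $S$.
\item If $H$ contains a rank-one element, then so does $T^N$.
\end{enumerate}
In particular, an infinite HHG is a product HHS with unbounded factors, or it has a rank-one element in $T^N$ for every generating set $T$.
\end{thmi}

This is the uniform version of Propositions~9.2 and~9.4 and Theorem~9.14 of \cite{DHS17}, for uniformly proper actions. Zalloum \cite{Zal} found uniformly short Morse elements for generating sets of irreducible, virtually torsion-free HHGs.

\subsection*{Method and questions}
The arguments of \cite{ANS,Zal} start from a short element of infinite order. We start from Theorem~\ref{thm:fixed}, which needs no properness: after passing to a subgroup of bounded index, $T$ almost fixes a point in all domains except those nested in boundedly many domains of definite rate. Its proof rests on one observation. If a domain has transverse translates, then the relative projections of nearby such translates single out an almost invariant point in its hyperbolic space. We do not use the boundary.

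The constants $N$ are not explicit, because Lemma~\ref{lem:simultaneous} uses an ultralimit. We also leave the following open.

\begin{question}
Does Theorem~\ref{thm:tits} hold for cocompactly cubulated groups without factor systems? Does the equality $\BIG(g)=\mathfrak A(H)$ hold for infinitely generated subgroups of HHGs?
\end{question}

\subsection*{Outline of this paper}
Section~\ref{sec:background} lists the results we quote. Section~\ref{sec:fixed} constructs almost fixed points, and Section~\ref{sec:count} counts elements of small displacement. Theorem~\ref{thm:tits} and Corollary~\ref{cor:growth} are proved in Section~\ref{sec:tits}, and Theorems~\ref{thm:omnibus} and~\ref{thm:rank} in Section~\ref{sec:omnibus}.

\section{Background}\label{sec:background}

\subsection{Hierarchically hyperbolic spaces}
Fix an HHS $(\X,\Dom)$, normalized as in \cite[Proposition~1.16]{DHS17}. We write $U\propnest V$ for proper nesting. The bounded set $\rho^U_V\subset\C V$ is \emph{defined} when $U\propnest V$ or $U\trans V$. Recall that $U\nest V\perp W$ implies $U\perp W$.

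Let $c$ bound the cardinalities of nested chains and of pairwise orthogonal sets. The \emph{level} of $U$ is the largest cardinality of a nested chain with maximum $U$. Distinct domains of equal level are orthogonal or transverse. For bounded $A,B\subset\C U$ we put $\dist_U(A,B)=\diam(A\cup B)$, so that the triangle inequality holds, and we suppress $\pi_U$ from the notation.

There exists $E\ge1$ for which the following hold.
\begin{enumerate}[(H1)]
\item Each $\C U$ is geodesic and $E$--hyperbolic. The sets $\pi_U(x)$ and $\rho^V_U$ have diameter at most $E$. Each $\pi_U$ is $(E,E)$--coarsely Lipschitz, and each $p\in\C U$ satisfies $\dist_U(x,p)\le E$ for some $x\in\X$.
\item \textbf{(Consistency.)} If $U\trans V$, then $\min\{\dist_U(x,\rho^V_U),\dist_V(x,\rho^U_V)\}\le E$ for all $x$. If $U,U'$ are nested or orthogonal, then $\dist_V(\rho^U_V,\rho^{U'}_V)\le E$ whenever both sets are defined.
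\item \textbf{(Bounded geodesic image.)} If $V\propnest W$ and $\dist_V(x,y)>E$, then every geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes within $E$ of $\rho^V_W$.
\item \textbf{(Passing up.)} For each $K$ there exists $P(K)$ with the following property. If $P(K)$ distinct domains $V\nest W$ satisfy $\dist_V(x,y)>E$, then one of them is properly nested in some $W'\nest W$ with $\dist_{W'}(x,y)>K$.
\item \textbf{(Uniqueness.)} Given $x,y$, only finitely many $V$ satisfy $\dist_V(x,y)>E$. Moreover, $\dist_\X(x,y)$ is bounded in terms of $\sup_V\dist_V(x,y)$.
\item \textbf{(Splicing.)} Given pairwise orthogonal $U_1,\dots,U_m$ and $x,z_1,\dots,z_m\in\X$, there exists $y\in\X$ such that: $\dist_V(y,z_i)\le E$ if $V\nest U_i$; $\dist_V(y,\rho^{U_i}_V)\le E$ if $\rho^{U_i}_V$ is defined; and $\dist_V(y,x)\le E$ if $V\perp U_i$ for all $i$. We say that $y$ is obtained by \emph{splicing the $z_i$ into $x$ along the $U_i$}.
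\item \textbf{(Medians.)} If $o$ lies on a geodesic from $\pi_W(a)$ to $\pi_W(b)$, then there exists $z\in\X$ with $\dist_W(z,o)\le E$ and $\dist_V(a,z)\le\dist_V(a,b)+E$ for all $V$.
\item \textbf{(Helly property.)} Given finitely many pairwise intersecting sets $A_i\subseteq\X$, there exists $y\in\X$ such that $\dist_V(y,a)\le2\diam\pi_V(A_i)+E$ for all $i$, all $a\in A_i$ and all $V$.
\end{enumerate}

Items (H1)--(H3) come from the axioms and \cite[Lemma~1.5]{DHS17}. Items (H4) and (H5) are Lemma~2.5 and the distance formula of \cite{BHS19}. Item (H6) is the construction of standard product regions \cite[Section~5]{BHS19}, applied at most $c$ times. For (H7), take the coarse median \cite[Section~7]{BHS19} of $a$, $b$ and a point projecting near $o$.

Item (H8) follows from a theorem of Haettel, Hoda and Petyt \cite[Theorem~3.5]{HHP}: a finite family of pairwise intersecting, uniformly hierarchically quasiconvex sets has a point at bounded distance from every member, with a bound independent of the size of the family. Apply it to the hulls of the $A_i$. These are uniformly hierarchically quasiconvex, and they project uniformly close to the union of the geodesics between points of $\pi_V(A_i)$ \cite[Section~6]{BHS19}.

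An \emph{action by automorphisms} consists of an isometric action on $\X$, an action on $\Dom$ preserving the relations, and isometries $g\colon\C U\to\C gU$ that compose correctly and satisfy $g\pi_U(x)=\pi_{gU}(gx)$ and $g\rho^V_U=\rho^{gV}_{gU}$. An HHG acts on itself in this way \cite[Section~2.1]{DHS20}. We fix such an action of a group $G$ and take $T\subseteq G$. A constant is \emph{uniform} if it does not depend on $T$.

\subsection{Isometries of hyperbolic spaces}
Let $Y$ be a geodesic $\delta$--hyperbolic space with $\delta>0$. We write $O(\delta)$ for a quantity bounded by a universal multiple of $\delta$. Put
\[
\tau(g)=\lim_n\tfrac1n\dist(o,g^no),\qquad \ell(T)=\lim_n\tfrac1n\max_{h\in T^n}\dist(o,ho).
\]

\begin{thm}[Breuillard--Fujiwara {\cite[Lemma~1.1, Theorem~1.4]{BF}}]\label{thm:BF}
If $T$ acts on $Y$ by isometries, then some point is moved at most $\ell(T)+O(\delta)$ by every element of $T$, and some $h\in T^2$ has $\tau(h)\ge\ell(T)-O(\delta)$.
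\end{thm}

\begin{thm}[Clay--Uyanik {\cite[Theorem~5.1]{CU}}, for trees]\label{thm:CU}
If a group acts on finitely many real trees and has a loxodromic element on each, then it has an element that is loxodromic on all of them.
\end{thm}

We also use the following standard consequences of hyperbolicity; see \cite{CDP} for background.
\begin{enumerate}[(Y1)]
\item We have $\tau(g)\ge\dist(o,g^2o)-\dist(o,go)-O(\delta)$ for all $g$ and $o$.
\item The fixed points $g^\pm$ of a loxodromic $g$ are joined by a $(1,O(\delta))$--quasigeodesic $\alpha\colon\R\to Y$, called an \emph{axis}. On the group of isometries fixing $g^+$ and $g^-$ there is a homogeneous quasimorphism $\beta$, of defect $O(\delta)$, with $\beta(g)=\tau(g)$ and $\dist(z\alpha(t),\alpha(t+\beta(z)))=O(\delta)$ for all $z,t$. If $\tau(g)$ exceeds a universal multiple of $\delta$, then $\dist(o,\alpha)\le\dist(o,go)+O(\delta)$ for all $o$.
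\item Let $\alpha,\alpha'$ be $(1,O(\delta))$--quasigeodesic rays whose initial points are at distance at most $D$. Suppose their endpoints have Gromov product at least $D'$ at $\alpha(0)$. Then there exists $\sigma$, with $|\sigma|\le D+O(\delta)$, such that $\dist(\alpha'(t),\alpha(t+\sigma))=O(\delta)$ for $D+O(\delta)\le t\le D'-D-O(\delta)$.
\item Suppose that all distinct letters $y,y'\in\{g_1^{\pm1},\dots,g_r^{\pm1}\}$ satisfy $(yo|y'o)_o\le D$ and $\dist(o,yo)>2D+O(\delta)$. Then $g_1,\dots,g_r$ form a free basis.
\end{enumerate}

\subsection{Rates}

\begin{defn}[Rate]\label{defn:rate}
The \emph{rate} of $T$ in a domain $U$ is
\[
\ell_U(T)=\limsup_n\tfrac1n\max_{h\in T^n}\dist_U(x,hx).
\]
Let $\PP(H)$ be the set of domains with finite $H$--orbit and positive rate.
\end{defn}

The rate is independent of $x$, is constant on $H$--orbits, and satisfies $\ell_U(T^n)=n\ell_U(T)$. The set $\PP(H)$ does not depend on the generating set, and $\Lox(g)=\PP(\langle g\rangle)$.

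\begin{lem}\label{lem:rates}
\begin{enumerate}
\item Suppose that $[H:H_1]\le M$ and $n\ge4M$. Then $T_1=T^n\cap H_1$ generates $H_1$, and $\ell_U(T_1)\ge\frac n2\ell_U(T)$ for all $U$. In particular, $\PP(H_1)=\PP(H)$.
\item The set $\PP(H)$ is pairwise orthogonal, so $|\PP(H)|\le c$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose right coset representatives for $H_1$ in $T^M$, including $1$. Cutting a word into pieces of length $n-2M$ writes any element of $T^{j(n-2M)}$ as a product of $j$ elements of $T_1$ and a representative. This gives (1).

Suppose that $U,V\in\PP(H)$ and that $\rho^U_V$ is defined. A finite-index subgroup fixes $U$ and $V$, and hence preserves the bounded set $\rho^U_V$. So $V$ has rate $0$, a contradiction.
\end{proof}

\section{Almost fixed points}\label{sec:fixed}

In this section we prove the following, with no assumption on the action.

\begin{thm}[Almost fixed points]\label{thm:fixed}
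There exist $M\in\mathbb N$ and $R,\eta>0$, depending only on $(\X,\Dom)$, with the following property. For every $T$, there are a subgroup $H'\le H$ of index at most $M$ and a point $x\in\X$ such that
\[
\dist_V(x,hx)\le R
\]
for all $h\in T\cap H'$ and all $V$ that are not nested in any $U\in\PP(H)$ with $\ell_U(T)\ge\eta$.
\end{thm}

The constants are the same for all powers of $T$, and we will use this repeatedly.

\subsection{Chains}
A \emph{chain} is a sequence $(U_i)_{i\in\Z}$ of domains such that $U_i\trans U_{i+1}$ and $\dist_{U_i}(\rho^{U_{i-1}}_{U_i},\rho^{U_{i+1}}_{U_i})>10E$ for all $i$. An element $w$ \emph{shifts} the chain if there exists $p\ge1$ with $wU_i=U_{i+p}$ for all $i$. Such sequences are used in a similar way in \cite{Man13,PS,Zal}.

\begin{lem}\label{lem:chain}
If $w$ shifts a chain, then for all $x\in\X$ and $n\ge1$, at least $n-1$ distinct domains $U$ of the chain satisfy $\dist_U(x,w^nx)>E$.
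\end{lem}

\begin{proof}
For $y\in\X$, let $I(y)=\{i:\dist_{U_i}(y,\rho^{U_{i+1}}_{U_i})>E\}$. If $i-1\in I(y)$, then consistency gives $\dist_{U_i}(y,\rho^{U_{i-1}}_{U_i})\le E$. It follows that $I(y)$ is closed upwards, and that
\begin{equation}\label{eq:between}
i-1\in I(y),\quad i\notin I(y')\qquad\Longrightarrow\qquad\dist_{U_i}(y,y')>8E.
\end{equation}
A point $z_j$ obtained by splicing along $U_j$ satisfies $j-1\notin I(z_j)$ and $j+1\in I(z_j)$. If $U_i=U_j$ with $i<j$, then we may take $z_i=z_j$. This forces $j=i+1$, contradicting $U_i\trans U_{i+1}$. So the $U_i$ are distinct.

If $I(x)$ were empty or all of $\Z$, then \eqref{eq:between} would give infinitely many $i$ with $\dist_{U_i}(x,z_0)>8E$, contradicting (H5). So $I(x)$ has a least element $i_0$, and $I(w^nx)$ has least element $i_0+np$. Now apply \eqref{eq:between} for $i_0<i<i_0+np$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}
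We prove by downward induction on $k$ that the theorem holds for domains $V$ of level at least $k$, with $\eta\le1$. This is vacuous for $k=c+1$. Suppose that $M,R,\eta$ work for levels greater than $k$. Let $P=P(R)$ be as in (H4), and put $J=4M(4c+4)(P+1)$.

\textbf{Setup:} Apply the induction hypothesis to $T^J$, obtaining a subgroup $H_1$ and a point $x$. Let $\mathfrak U$ be the set of domains that are not nested in any $U\in\PP(H)$ with $\ell_U(T)\ge\eta/J$. This set is $H$--invariant and closed upwards under nesting. Let $\mathfrak L$ and $\mathfrak L^+$ consist of its members of level $k$ and of level greater than $k$, respectively. Then
\begin{equation}\label{eq:higher}
\dist_V(x,hx)\le R\qquad(V\in\mathfrak L^+,\ h\in T^J\cap H_1).
\end{equation}
By (H4), for each such $h$, fewer than $P$ domains $U\in\mathfrak L$ satisfy $\dist_U(x,hx)>E$. Let $T_1=T^{4M}\cap H_1$, which generates $H_1$. Lemma~\ref{lem:chain}, with $n=P+1$, shows that
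\begin{equation}\label{eq:nochain}
\text{no element of $T_1^{4c+4}$ shifts a chain in $\mathfrak L$.}
\end{equation}

Let $\mathfrak N$ be the set of $U\in\mathfrak L$ whose $H_1$--orbit is not pairwise orthogonal. For $U\in\mathfrak N$, the set $T_1^cU$ is either the whole orbit or has more than $c$ elements. In both cases it contains a transverse pair. So we can choose $g_U\in T_1^{2c}$ with $g_UU\trans U$. Put $b_U=\rho^{g_UU}_U$.

\textbf{The sets $b_U$ are almost equivariant:} Let $U\in\mathfrak N$, and let $g,h\in T_1^{2c+2}$ satisfy $gU\trans U$ and $hU\trans U$. We have
\begin{equation}\label{eq:inverse}
\dist_U(\rho^{g^{-1}U}_U,\rho^{gU}_U)\le10E,
\end{equation}
since otherwise $(g^iU)_i$ is a chain, contradicting \eqref{eq:nochain}. The same holds for $h$.

Suppose that $\dist_U(\rho^{gU}_U,\rho^{hU}_U)>20E$. Then both $\dist_U(\rho^{h^{-1}U}_U,\rho^{gU}_U)$ and $\dist_U(\rho^{g^{-1}U}_U,\rho^{hU}_U)$ exceed $10E$. Hence
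\[
\dots,\ h^{-1}U,\ U,\ gU,\ ghU,\ ghgU,\ \dots
\]
is a chain shifted by $gh$, again contradicting \eqref{eq:nochain}. So $\dist_U(\rho^{gU}_U,\rho^{hU}_U)\le20E$. Applying this in the domain $tU$ to the elements $tg_Ut^{-1}$ and $g_{tU}$ gives
\begin{equation}\label{eq:equivariant}
\dist_{tU}(tb_U,b_{tU})\le20E\qquad(t\in T_1).
\end{equation}

\textbf{The sets $b_U$ are consistent:} Let $U,V\in\mathfrak N$ be transverse. We claim that
\begin{equation}\label{eq:consistent}
\min\{\dist_U(b_U,\rho^V_U),\dist_V(b_V,\rho^U_V)\}\le20E.
\end{equation}
Suppose not, and write $g=g_U$ and $h=g_V$. By \eqref{eq:inverse}, both of $\rho^{g^{\pm1}U}_U$ are more than $10E$ from $\rho^V_U$, and both of $\rho^{h^{\pm1}V}_V$ are more than $10E$ from $\rho^U_V$. These four inequalities say that
\[
\dots,\ g^{-1}U,\ U,\ V,\ hV,\ hU,\ hgU,\ hgV,\ \dots
\]
is a chain shifted by $hg$. This contradicts \eqref{eq:nochain}.

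\textbf{Realizing the $b_U$:} Let $A_0=T_1^{2c}x$, and for $U\in\mathfrak N$ let
\[
A_U=\{y\in\X:\dist_U(y,b_U)\le25E\}.
\]
These sets intersect pairwise. Indeed, consistency for $U\trans g_UU$ shows that $\dist_U(x,b_U)\le E$ or $\dist_U(g_U^{-1}x,\rho^{g_U^{-1}U}_U)\le E$. So $A_0$ meets $A_U$, by \eqref{eq:inverse}. If $U\perp V$, then splicing along $U$ and $V$ gives a point of $A_U\cap A_V$. If $U\trans V$, then by \eqref{eq:consistent} we may assume that $\dist_V(b_V,\rho^U_V)\le20E$. Splicing a point that projects near $b_U$ along $U$ then gives a point of $A_U\cap A_V$.

Apply (H8) to $A_0$ and those $A_U$ for which $\diam\pi_U(A_0)>E$; there are finitely many by (H5). We obtain $y\in\X$ with $\dist_U(y,b_U)\le126E$ for these $U$. The same bound holds for the other $U\in\mathfrak N$, since $\dist_U(y,a)\le3E$ for $a\in A_0\cap A_U$. By \eqref{eq:higher}, we also have $\dist_V(y,x)\le4R+E$ for $V\in\mathfrak L^+$. Combining these bounds with \eqref{eq:higher} and \eqref{eq:equivariant} gives a uniform $R_1$ such that
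\begin{equation}\label{eq:y}
\dist_V(y,ty)\le R_1\qquad(V\in\mathfrak N\cup\mathfrak L^+,\ t\in T_1).
\end{equation}

\textbf{Domains with orthogonal orbits:} Let $\mathfrak B$ be a maximal pairwise orthogonal subset of $\mathfrak L-\mathfrak N$, and let $H'$ be its pointwise stabilizer in $H_1$. Then $[H:H']\le Mc^c$. Each $U\in\mathfrak B$ has finite $H$--orbit and lies in $\mathfrak U$, so $\ell_U(T)<1$. By Theorem~\ref{thm:BF}, some $p_U\in\C U$ is moved at most $1+O(E)$ by $T\cap H'$. Let $z$ be obtained by splicing points that project near the $p_U$ into $y$ along $\mathfrak B$.

Let $h\in T\cap H'\subseteq T_1$ and $V\in\mathfrak L\cup\mathfrak L^+$. There are three cases.
\begin{itemize}
\item If $V\in\mathfrak B$, then $\dist_V(z,hz)\le1+O(E)$.
\item If $\rho^U_V$ is defined for some $U\in\mathfrak B$, then $z$ and $hz$ both project $E$--close to it, because $hU=U$.
\item Otherwise $V$ is orthogonal to all of $\mathfrak B$, since its level is at least $k$. By maximality, $V\in\mathfrak N\cup\mathfrak L^+$, and \eqref{eq:y} gives $\dist_V(z,hz)\le R_1+2E$.
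\end{itemize}
This completes the inductive step, with $\eta$ replaced by $\eta/J$.\qed

\section{Elements of small displacement}\label{sec:count}

Throughout this section, the action of $G$ is uniformly proper.

\subsection{A counting lemma}
The next lemma adapts the proof of the acylindricity theorem \cite[Theorem~14.3]{BHS17} to several orthogonal domains.

\begin{lem}\label{lem:count}
For each $\epsilon>0$ there exist $L,B\in\mathbb N$ with the following property. Let $\WW$ be a possibly empty set of pairwise orthogonal domains, and let $x\in\X$. For each $W\in\WW$, choose two points of $\C W$ at distance at least $L$. Then at most $B$ elements $f\in G$ satisfy both of the following:
\begin{itemize}
\item $f$ fixes each $W\in\WW$ and moves both chosen points of $\C W$ at most $\epsilon$;
\item $\dist_V(x,fx)\le\epsilon$ for every $V$ orthogonal to all of $\WW$.
\end{itemize}
\end{lem}

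\begin{proof}
Let $F$ be the set of such elements, and fix $W\in\WW$. We will find $z\in\X$ and a partition of $F$ into boundedly many classes such that
\begin{equation}\label{eq:class}
\dist_V(fz,f'z)\le2s\qquad\text{for all $V\nest W$ and all $f,f'$ in the same class.}
\end{equation}
Here $s$ and the number of classes will depend only on $\epsilon$ and the HHS.

Choose $a,b\in\X$ projecting $E$--close to two points at distance $L$ on a geodesic between the chosen points. Let $\gamma$ be a geodesic from $\pi_W(a)$ to $\pi_W(b)$, with midpoint $o$. By hyperbolicity, there is an integer $s\ge100E$, depending only on $\epsilon$ and $E$, such that $F$ moves each point of $\gamma$ at most $s/10$. We take $L=(4c+12)s$.

For $V\propnest W$, put $e(V)=\dist_W(o,\rho^V_W)$. Then $|e(fV)-e(V)|\le s/10$ for $f\in F$. By (H2), $|e(V)-e(V')|\le E$ when $V,V'$ are nested or orthogonal. By (H3),
\begin{equation}\label{eq:ends}
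\dist_V(a,fa)\le E\quad\text{and}\quad\dist_V(b,fb)\le E\qquad(f\in F,\ e(V)\le(2c+2)s).
\end{equation}
Let $\mathfrak K_k$ be the set of $V\propnest W$ of level $k$ with $e(V)\le2ks$ and $\dist_V(a,b)>10E$.

\textbf{Some $\mathfrak K_k$ is nonempty:} Take the largest such $k$, and let $U\in\mathfrak K_k$. By \eqref{eq:ends}, $\dist_{fU}(a,b)>8E$ for all $f\in F$. Suppose that $|FU|\ge P(2L)$. Then some $fU$ is properly nested in a domain $W'\nest W$ with $\dist_{W'}(a,b)>2L$. We have $W'\ne W$, because $\dist_W(a,b)<2L$. Also $e(W')\le(2k+1)s$. So $W'\in\mathfrak K_{k'}$ for some $k'>k$, a contradiction. Hence $|FU|<P(2L)$.

Partition $F$ according to the value of $fU$, and let $z$ be obtained by splicing $a$ into $a$ along $U$. Suppose that $fU=f'U=U'$ and $V\nest W$. If $\rho^{U'}_V$ is defined, then $fz$ and $f'z$ both project $E$--close to it. Otherwise $V\nest U'$ or $V\perp U'$, so $e(V)\le(2k+1)s$. Then
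\[
\dist_V(fz,a)\le\dist_V(fz,fa)+\dist_V(fa,a)\le2E,
\]
and likewise for $f'$. This proves \eqref{eq:class}.

\textbf{Every $\mathfrak K_k$ is empty:} Let $z$ be given by (H7). We use a single class, and show that $\dist_V(z,fz)\le s$ for all $f\in F$ and $V\nest W$. We have $\dist_W(z,fz)\le s/10+2E$. If $e(V)>s$, then (H3) gives $\dist_V(z,fz)\le E$. If $e(V)\le s$, then $V$ and $f^{-1}V$ both have $e\le2s$. Hence $\dist_V(a,z)\le11E$ and $\dist_V(fa,fz)\le11E$, and \eqref{eq:ends} gives $\dist_V(z,fz)\le23E$.

\textbf{Conclusion:} Take the common refinement of the partitions for all $W\in\WW$, and let $y$ be obtained by splicing the corresponding points $z$ into $x$. If $f,f'$ lie in the same class, then $\dist_V(fy,f'y)\le2s+2\epsilon+2E$ for every $V\in\Dom$. By (H5), $\dist_\X(y,f^{-1}f'y)$ is bounded. Uniform properness now bounds the size of each class.
\end{proof}

\subsection{Abelian subgroups}
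For HHGs, parts (1) and (2) of the next lemma are known; see \cite{HHP}, and see \cite{AH} for a detailed study of abelian subgroups. We give a short proof that covers our setting.

\begin{lem}\label{lem:abelian}
\begin{enumerate}
\item Finite subgroups of $G$ have bounded order.
\item If $A\le G$ is virtually $\Z^n$, then $n\le c$.
\item If such an $A$ lies in a finitely generated group $H\le G$ that commensurates it, then $A$ is virtually central in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Theorem~\ref{thm:fixed} with $T$ equal to the finite subgroup. Then apply Lemma~\ref{lem:count} with $\WW=\emptyset$.

For (2), pass to a finite-index subgroup so that $A\cong\Z^n$ fixes each $W\in\PP(A)$. By Theorem~\ref{thm:BF}, applied to a large power of a generating set, $A$ contains a loxodromic isometry of $\C W$. Since $A$ is abelian, it fixes both endpoints of this isometry, and the quasimorphism $\beta_W$ from (Y2) is a homomorphism on $A$. Let $\beta=(\beta_W)\colon A\to\R^{\PP(A)}$.

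Let $Q\subset A$ be a finite set on which $\|\beta\|_\infty\le E$. Apply Theorem~\ref{thm:fixed} to a generating set of $A$ containing $Q^{-1}Q$, obtaining $H'$ and $x$. Elements of $Q^{-1}Q\cap H'$ move the points of each axis by $O(E)$. They move $x$ at most $R$ in every domain orthogonal to $\PP(A)$. By Lemma~\ref{lem:count}, their number is at most some $B$ independent of $Q$, so $|Q|\le MB$. Hence $\beta$ is injective with discrete image, and $n\le|\PP(A)|\le c$.

For (3), note that $\PP(A)$ and the two-point limit sets of $A$ in the spaces $\C W$ depend only on the commensurability class of $A$. So a finite-index subgroup $H_0\le H$ fixes every $W\in\PP(A)$ and all of these limit points. Each $\beta_W$ is then invariant under conjugation by $H_0$. Since $\beta$ is injective on $A$, every $h\in H_0$ centralizes $A\cap h^{-1}Ah$. Intersecting these subgroups over a finite generating set of $H_0$ gives a finite-index subgroup of $A$ centralized by $H_0$.
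\end{proof}

\section{The uniform Tits alternative}\label{sec:tits}

\subsection{Simultaneous loxodromics}

\begin{lem}\label{lem:simultaneous}
There exist $N_0,\Lambda_0\in\mathbb N$, depending only on $c$, with the following property. Suppose that a group $\langle T\rangle$ acts on geodesic $\delta$--hyperbolic spaces $Y_1,\dots,Y_m$, where $m\le c$, and that $\ell_i(T)\ge\Lambda_0\delta$ for all $i$. Then some $g\in T^{N_0}$ satisfies $\tau_i(g)\ge\ell_i(T)$ for all $i$.
\end{lem}

\begin{proof}
Otherwise, for some fixed $m$ and all large $n$, there is a counterexample $T_n,(Y_{i,n})_i$ with $N_0=\Lambda_0=n$. Rescale each $Y_{i,n}$ so that $\ell_i(T_n)=1$. It is then $\frac1n$--hyperbolic. For large $n$, Theorem~\ref{thm:BF} gives a point $o_{i,n}\in Y_{i,n}$ moved at most $2$ by $T_n$, and an element $h_{i,n}\in T_n^2$ with $\tau_i(h_{i,n})\ge\frac12$.

The ultralimits of the pointed spaces $(Y_{i,n},o_{i,n})$ are real trees. The free group on $y_1,\dots,y_m$ acts on each of them, with $y_j$ acting as $(h_{j,n})_n$, and $y_i$ is loxodromic on the $i$th tree. By Theorem~\ref{thm:CU}, some word $w$ has translation length greater than $2$ on every tree. So $\dist(o,w^2o)-\dist(o,wo)>2$ at each basepoint $o$.

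These inequalities persist in the spaces $Y_{i,n}$ for infinitely many $n$. By (Y1), the element $w(h_{1,n},\dots,h_{m,n})\in T_n^{2|w|}$ then has translation length at least $1$ on every $Y_{i,n}$, once $n$ is large. This is a contradiction.
\end{proof}

\subsection{Choosing a scale}
Let $M,R,\eta$ be as in Theorem~\ref{thm:fixed}, and put $M_1=M\cdot c!$.

\begin{lem}\label{lem:scale}
For all $\Lambda>0$ and $k\in\mathbb N$, there exists $n_0$ with the following property. For every $T$, there are a subgroup $H_1\le H$ of index at most $M_1$, an integer $n\in[4M_1,n_0]$, a set $\WW\subseteq\PP(H)$ and a point $x\in\X$ such that, with $T_1=T^n\cap H_1$:
\begin{enumerate}
\item $H_1$ fixes each $W\in\WW$, and $\ell_W(T_1)\ge\Lambda$;
\item $\dist_V(x,hx)\le R$ for all $h\in T_1^k$ and all $V$ orthogonal to all of $\WW$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $a\ge\max\{4M_1,2\Lambda/\eta\}$, and let $q=ak$. Since $|\PP(H)|\le c$, there exists $j\in\{0,\dots,c\}$ such that no member of $\PP(H)$ has rate in $[\eta q^{-j-1},\eta q^{-j})$. Let $\WW$ consist of the members of $\PP(H)$ with rate at least $\eta q^{-j}$. Apply Theorem~\ref{thm:fixed} to $T^{q^{j+1}}$. The domains that it excludes are exactly those nested in members of $\WW$.

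Let $H_1$ be the pointwise stabilizer of $\WW$ in $H'$, and let $n=aq^j$. Then (1) follows from Lemma~\ref{lem:rates}. Part (2) holds because $T_1^k\subseteq T^{q^{j+1}}\cap H'$.
\end{proof}

\subsection{Ping-pong or commutation}
For the rest of this section, the action is uniformly proper. Let $r(T)$ be the largest cardinality of a free basis in $T$, with the convention that $r(T)\ge1$. The use of commutators below is familiar from acylindrical actions on a single hyperbolic space; here it is carried out in several domains at once.

\begin{prop}\label{prop:cover}
There is a uniform $N_1$ such that every $T$ meets at most $M_1(4r(T^{N_1}))^c$ left cosets of some finitely generated virtually abelian subgroup of $H$.
\end{prop}

\begin{proof}
\textbf{Constants:} Let $\epsilon\ge R$ be larger than a sufficiently large universal multiple of $E$. Let $L,B$ be given by Lemma~\ref{lem:count}, and let $N_0,\Lambda_0$ be given by Lemma~\ref{lem:simultaneous}. Put
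\[
K=4N_0+4,\quad\Theta=100K(B+1),\quad k=4(B+1)N_0,\quad\Lambda=\max\{L,\Lambda_0E,\epsilon\}.
\]
Apply Lemma~\ref{lem:scale} to obtain $n_0,H_1,T_1,\WW$ and $x$. Let $N_1=n_0(3\Theta N_0+2)$ and $r=r(T^{N_1})$. By Lemma~\ref{lem:simultaneous}, there exists $g\in T_1^{N_0}$ with $\tau_W(g)\ge\ell_W(T_1)$ for all $W\in\WW$. If $\WW$ is empty, take $g=1$.

When working in $\C W$, we write $\ell=\ell_W(T_1)$ and $\tau=\tau_W(g)$, and let $\alpha$ be an axis of $g$. By Theorem~\ref{thm:BF}, some point is moved at most $2\ell$ by $T_1$. By (Y2), it lies within $(2N_0+1)\ell$ of $\alpha$. So we can parametrize $\alpha$ so that $o=\alpha(0)$ is moved at most $K\ell$ by $T_1$. Also, $\ell\le\tau\le K\ell$.

\textbf{Ping-pong:} Call two points of $\partial\C W$ \emph{close} if their Gromov product at $o$ exceeds $\Theta\ell$. For $u\in T_1$, the points $ug^+$ and $ug^-$ are not close, since their product is at most $K\ell+O(E)$. Let $D_W\subseteq T_1$ be maximal such that the $2|D_W|$ points $ug^\pm$, for $u\in D_W$, are pairwise not close.

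For $u\in D_W$, the letter $y=ug^{\pm3\Theta}u^{-1}$ satisfies $\dist(o,yo)\ge3\Theta\ell$ and
\[
(yo|ug^\pm)_o\ge3\Theta\tau-2K\ell-O(E)>2\Theta\ell.
\]
By hyperbolicity, distinct letters $y,y'$ therefore satisfy $(yo|y'o)_o\le\Theta\ell+O(E)$. By (Y4), the elements $ug^{3\Theta}u^{-1}$ form a free basis. They lie in $T^{N_1}$, so $|D_W|\le r$.

By maximality, for every $u\in T_1$ there is a sign $s\in\{+,-\}$ such that $ug^s$ is close to one of the $2|D_W|$ points above. Label $u$ by such a sign and such a point. Doing this for every $W\in\WW$ divides $T_1$ into at most $(4r)^c$ classes.

\textbf{Commutation:} Let $u,u'$ lie in the same class, and put $h=u^{-1}u'\in T_1^2$. We claim that $h$ commutes with $g^{B!}$. Consider the elements
\[
f_a=g^{-a}h^{-1}g^ah\in T_1^k\qquad(0\le a\le B).
\]
Fix $W\in\WW$, and let $s$ be the sign in the common label. Then $(ug^s|u'g^s)_o\ge\Theta\ell-O(E)$, so $(g^s|hg^s)_o\ge(\Theta-2K)\ell$. Also $\dist(o,ho)\le2K\ell$. By (Y3), there exists $\sigma$ such that
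\[
\dist(h\alpha(t),\alpha(t+\sigma))=O(E)\qquad\text{whenever }3K\ell\le st\le(\Theta-5K)\ell.
\]
If $\Theta\ell/3\le st\le2\Theta\ell/3$, then this applies at both $t$ and $t+a\tau$, because $a\tau\le\Theta\ell/100$. Using also (Y2), we get
\[
g^ah\alpha(t)\approx\alpha(t+\sigma+a\tau)\approx h\alpha(t+a\tau)\approx hg^a\alpha(t).
\]
Each error is $O(E)$, independently of $a$. So every $f_a$ moves $\alpha(t)$ at most $\epsilon$, for all $t$ in an interval of length $\Theta\ell/3$. This interval provides two points at distance at least $L$.

By Lemma~\ref{lem:scale}(2) and Lemma~\ref{lem:count}, the $f_a$ take at most $B$ values. So $f_a=f_b$ for some $a<b$. Then $h$ commutes with $g^{b-a}$, which proves the claim.

\textbf{The abelian subgroup:} Let $Q$ be the set of elements of $T_1^2$ that commute with $g^{B!}$, and let $A=\langle Q\rangle$. By the claim, $T_1$ meets at most $(4r)^c$ left cosets of $A$. If $t,t'\in T$ lie in the same left coset of $H_1$, then $t^{-1}t'\in T_1$. So $T$ meets at most $M_1(4r)^c$ left cosets of $A$.

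It remains to show that $A$ is virtually abelian. It fixes $g^\pm$ in every $\partial\C W$. A homogeneous quasimorphism of defect $O(E)$ is $O(E)$ on commutators. Hence, by (Y2), commutators of elements of $A$ move every point of every axis at most $\epsilon$.

Fix $q\in Q$. The commutators $[v,q]$ with $v\in Q^B$ lie in $T_1^k$, so Lemma~\ref{lem:count} shows that there are at most $B$ of them. Thus $q$ has at most $B$ conjugates by elements of $Q^B$. The set of conjugates of $q$ by elements of $Q^j$ grows strictly with $j$ until it is the whole conjugacy class in $A$. So this class is finite. Since $Q$ is finite, the centre of $A$ has finite index.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:tits} and Corollary~\ref{cor:growth}}

\begin{proof}[Proof of Theorem~\ref{thm:tits}]
\textbf{Making the subgroup virtually central:} Apply Proposition~\ref{prop:cover} to $T^{c+1}$, obtaining a subgroup $A_0$. Given $A_j$, suppose that there exists $t\in T$ such that $A_j\cap tA_jt^{-1}$ has infinite index in $A_j$. In that case, let $A_{j+1}$ be this intersection. The rank drops at each step. By Lemma~\ref{lem:abelian}(2), the process stops after at most $c$ steps, at a subgroup $A$. Since $T$ is symmetric, $H$ commensurates $A$. So $A$ is virtually central, by Lemma~\ref{lem:abelian}(3).

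Let $b_j$ be the number of left cosets of $A_j$ meeting $T^{c+1-j}$. The coset $uA_{j+1}$ is determined by $uA_j$ and $utA_j$, so $b_{j+1}\le b_j^2$. Thus there are uniform integers $C,N_2$ such that, for every $T$,
\begin{equation}\label{eq:cover}
\text{$T$ meets at most $C\,r(T^{N_2})^C$ left cosets of a virtually central $A\le H$.}
\end{equation}

\textbf{Rank two:} Let $r=r(T^{CN_2})$. Suppose that $r=1$. By \eqref{eq:cover} applied to $T^C$, the set $T^C$ meets at most $C$ cosets of a virtually abelian subgroup. The number of cosets met by $T^j$ grows strictly with $j$ until all cosets are met. So this subgroup has finite index, and $H$ is virtually abelian. We may therefore assume that $r\ge2$, which gives (1).

\textbf{Large rank:} Let $x_1,\dots,x_r$ be a free basis in $T^{CN_2}$. Let $C'$ bound the orders of finite subgroups of $G$, and choose a uniform $j$ with $2^{j-C}\ge CC'$. Consider the elements $wx_2x_1x_2^{-1}w^{-1}$, where $w$ ranges over the positive words of length $j$ in the $x_i$. They form a free basis, because the tree of prefixes of the words $wx_2$, with an $x_1$--loop attached at each end, is a folded graph.

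This basis lies in $T^{(2j+3)CN_2}$ and has $r^j\ge CC'r^C$ elements. With \eqref{eq:cover}, this proves (2). If the FC-centre is finite, then $A$ is finite. So $|T|\le C'Cr^C$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
A free basis of cardinality $r$ in $T^N$ gives $|T^{Nn}|\ge r^n$. This proves (1). It also proves the first assertion of (2), using $|T^n|\ge|T|$ when $1\le n<N$.

Suppose that the FC-centre is infinite. Torsion FC-groups are locally finite, so by Lemma~\ref{lem:abelian}(1) it contains an element $z$ of infinite order. The finitely many conjugates of $z$ generate a finitely generated FC-group, which is virtually abelian. Let $T_j=T\cup\{z^i:|i|\le j\}$. Then $|T_j^n|\le|T^n|\,p(jn)$ for a fixed polynomial $p$. So the exponential growth rates of the $T_j$ are bounded, whereas $|T_j|\to\infty$.

For (3), we may assume that $H$ is not virtually abelian. Let $r$ be the number of cosets in Theorem~\ref{thm:tits}(2). Ruzsa's triangle inequality gives $r^n\le|T^{Nn}|\le K^{Nn}|T|$ for all $n$. Hence $r\le K^N$.
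\end{proof}

\section{Omnibus elements and rank-rigidity}\label{sec:omnibus}

\subsection{The omnibus subgroup theorem}
We return to arbitrary actions by automorphisms.

\begin{lem}\label{lem:nested}
If $h\in H=\langle T\rangle$, then every $U\in\Lox(h)$ is nested in a member of $\PP(H)$.
\end{lem}

\begin{proof}
After passing to a power, $h$ fixes $U$ and has translation length greater than $R$ on $\C U$. Apply Theorem~\ref{thm:fixed} to $T\cup\{h^j:|j|\le M\}$. Some $h^j$ with $1\le j\le M$ lies in $H'$, and $\dist_U(x,h^jx)>R$. So $U$ is one of the excluded domains.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omnibus}]
\textbf{Part (2):} Let $H_1$ be the pointwise stabilizer of $\PP(H)$, which has index at most $c!$. Put
\[
n=\lceil\max\{4\cdot c!,\,2\Lambda_0E\}/\lambda(T)\rceil,\qquad T_1=T^n\cap H_1.
\]
By Lemma~\ref{lem:rates}, $\ell_W(T_1)\ge\Lambda_0E$ for all $W\in\PP(H)$. Lemma~\ref{lem:simultaneous} gives $g\in T^{nN_0}$ with $\tau_W(g)\ge1$ for all these $W$. By Lemma~\ref{lem:nested}, $g$ is an omnibus element.

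Since $\PP(H)$ and $\Lox(g')$ are pairwise orthogonal sets, it also follows that $\Lox(g')=\PP(H)$ for every omnibus element $g'$. The lower bound on length now follows from $\tau_W(g')\le|g'|_T\,\ell_W(T)$.

\textbf{Part (1), existence:} Let $H$ be arbitrary. For a finitely generated subgroup $H_1\le H$, let $\omega(H_1)$ be the sum of $(c+1)^{\mathrm{level}(W)}$ over $W\in\PP(H_1)$. These integers are bounded, so we can choose $H_1$ to maximize $\omega$. Let $g$ be an omnibus element of $H_1$.

Given $h\in H$, put $H_2=\langle H_1,h\rangle$. By Lemma~\ref{lem:nested}, each member of $\PP(H_1)=\Lox(g)$ is nested in a member of $\PP(H_2)$. One domain contributes more to $\omega$ than any $c$ domains of lower level. Maximality therefore forces $\PP(H_2)=\PP(H_1)$. By Lemma~\ref{lem:nested} again, each member of $\Lox(h)$ is nested in a member of $\Lox(g)$.

\textbf{Part (1), subgroups of an HHG:} Now let $\X=G$ and $H=\langle T\rangle$. Let $\mathfrak U$ be the set of domains not nested in a member of $\PP(H)$. It suffices to show that $H$ has bounded projection to each $V\in\mathfrak U$, since then $\mathfrak A(H)=\PP(H)=\Lox(g)$.

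Let $H_0$ be a finite-index subgroup of $H$ that fixes $\PP(H)$ pointwise and lies in every subgroup of index at most $M$. Let $T_0$ be a finite generating set for $H_0$. Apply Theorem~\ref{thm:fixed} to $T^k$, and splice $1\in G$ into the resulting point along $\PP(H)$. This gives $y_k\in G$ with
\begin{equation}\label{eq:yk}
\dist_V(y_k,hy_k)\le R+2E\qquad(V\in\mathfrak U,\ h\in T^k\cap H_0).
\end{equation}
For $t\in T_0$ and $V\notin\mathfrak U$, we have $\dist_V(y_k,ty_k)\le\dist_V(1,t)+2E$. By (H5), the elements $y_k^{-1}ty_k$ have bounded word length. So there is an infinite set of indices $k$ on which $y_k^{-1}ty_k$ is constant for each $t\in T_0$. Fix one such index $k_0$.

For $k$ in this set, $z=y_ky_{k_0}^{-1}$ centralizes $H_0$. It therefore preserves $\PP(H_0)=\PP(H)$, and hence $\mathfrak U$. Moreover, $\dist_V(y_{k_0},hy_{k_0})=\dist_{zV}(y_k,hy_k)$ for $h\in H_0$. Letting $k\to\infty$ in \eqref{eq:yk} shows that $H_0$, and hence $H$, has bounded projection to every $V\in\mathfrak U$.

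\textbf{Part (3):} Suppose that $W\in\PP(H)$ has $\ell_W(T)<\eta/(4Mcj)$, where $j\in\mathbb N$. We bound $j$. No domain nested in $W$ is nested in another member of $\PP(H)$. So Theorem~\ref{thm:fixed}, applied to $T^{4Mcj}$, gives a point $x$ and a subgroup $H_1$ of index at most $Mc$ fixing $W$ such that
\[
\dist_V(x,hx)\le R\qquad(V\nest W,\ h\in T_1^j),
\]
where $T_1=T^{4Mc}\cap H_1$.

The domain $W$ is the parallelism class of a convex subcomplex $F$. The group $H_1$ acts on $F$ by cubical automorphisms, by composing with the gate map. By the distance formula in $F$ \cite{BHS17}, the set $T_1^j$ moves the gate of $x$ at most a uniform $R'$. In a CAT(0) space, the minimal joint displacement of $T_1^j$ is at least $\sqrt j/2$ times that of $T_1$ \cite[Lemma~1.7]{BF}. So some $p\in F$ is moved at most $3R'/\sqrt j$ by $T_1$.

In the barycentric subdivision of $F$, the point $p$ has coordinate at least $1/(\dim\X+1)$ at some vertex $v$. If $j$ exceeds a uniform constant, then for each $t\in T_1$ the point $tp$ has positive coordinates at both $v$ and $tv$. These vertices then lie in a common simplex and are centres of cubes of equal dimension, so $tv=v$. Thus $H_1$ has bounded orbits in $\C W$, contradicting $W\in\PP(H)$.

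\textbf{Part (4):} We twist the product structure by a quasimorphism, following an idea from \cite{AHPZ}. Let $F_2=\langle a,b\rangle$. Define an odd function $\sigma\colon\Z\to\{-1,0,1\}$ by $\sigma(\pm n!)=\pm1$ for $n\ge1$, and $\sigma=0$ elsewhere. By Rolli's construction \cite{Rolli}, there is a homogeneous quasimorphism $\psi$ on $F_2$ that vanishes on $\langle a\rangle\cup\langle b\rangle$ and satisfies
\[
\psi(a^{k_1}b^{l_1}\cdots a^{k_s}b^{l_s})=\sum_i\sigma(k_i)\qquad(k_i,l_i\ne0).
\]
Define $\phi$ on $G=F_2\times\Z$ by $\phi(w,t)=\psi(w)+t$. By \cite[Lemma~4.15]{ABO}, $G$ has a Cayley graph $Y$, for a possibly infinite generating set, on which $\phi$ is a quasi-isometry to $\R$. An element is loxodromic on $Y$ exactly when $\phi$ does not vanish on it.

The map $(w,t)\mapsto(w,\phi(w,t))$ is a quasi-isometry $G\to F_2\times\R$. So $G$ has an HHG structure with a bounded maximal domain and two orthogonal domains, whose spaces are $Y$ and the Cayley tree of $F_2$.

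Let $m=2(2n)!$ and $T_n=\{1,a^{\pm m},b^{\pm1}\}$. In the cyclic reduction of an element of $T_n^n$, every exponent of $a$ has absolute value strictly between $(2n)!$ and $(2n+1)!$. So $\phi$ vanishes on $T_n^n$. However, $a^{(2n+2)!}b$ lies in $\langle T_n\rangle$, and $\phi$ takes the value $1$ on it. Hence $T_n^n$ contains no omnibus element.
\end{proof}

\subsection{Irreducible axials and rank-one elements}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $B$ be given by Lemma~\ref{lem:count} for $\epsilon=R$, and put $j=MB$. Suppose that every member of $\PP(H)$ has rate less than $\eta/2j$. Theorem~\ref{thm:fixed} applied to $T^{2j}$, together with Lemma~\ref{lem:count} for $\WW=\emptyset$, gives $|T^{2j}\cap H'|\le B$. Then $|T^j|\le MB=j$, which is impossible because $H$ is infinite.

So $\PP(H)$ contains a domain of rate at least $\eta/2j$. In particular, if $\PP(H)=\{W\}$, then $\lambda(T)$ is uniformly bounded below. In that case Theorem~\ref{thm:omnibus}(2) gives a uniformly short element that is loxodromic on $\C W$.

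If $S\in\PP(H)$, then $\PP(H)=\{S\}$, and this element is irreducible axial. Otherwise, the stabilizer in $H$ of any member of $\PP(H)$ has index at most $c$. This proves (1).

Suppose that $h\in H$ is rank-one, as witnessed by $U\in\Lox(h)$. By Lemma~\ref{lem:nested}, $U$ is nested in some $W\in\PP(H)$. Every domain orthogonal to $W$ is orthogonal to $U$, and so is bounded. Hence $\PP(H)=\{W\}$, and the short element found above is rank-one. This proves (2).

The last assertion follows from (2) and \cite[Theorem~9.14]{DHS17}, which says that an infinite HHG is a product HHS with unbounded factors or contains a rank-one element.
\end{proof}

\end{document}
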